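\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dn}{\,\mathrm d\nu}
\newcommand{\eps}{\varepsilon}

\title{On the splitting of Ricci shrinkers near generalized cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We prove that a Ricci shrinker which is pointed Gromov--Hausdorff close to
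$N\times\R^d$ splits off $\R^d$, for every compact Einstein shrinker $N$,
rigid or not. The same holds for a class of non-Einstein and noncompact
factors, including all compact K\"ahler--Ricci shrinker surfaces and the
four-dimensional Feldman--Ilmanen--Knopf shrinker.
\end{abstract}
\tableofcontents

\section{Introduction}

A Ricci shrinker $(M^n,g,f)$ is a connected complete Riemannian manifold with
a potential $f$ such that
\[
 \Ric+\nabla^2f=\tfrac12g,\qquad \mathrm R+|\nabla f|^2=f.
\]
Shrinkers model the finite-time singularities of Ricci flow, and from
dimension four on they have not been classified. One can still ask what lies
near a known example. We base each shrinker at a minimum point of $f$ and give
the shrinkers of dimension $n$ the pointed Gromov--Hausdorff topology, as
in~\cite{LLW}. A shrinker is \emph{rigid} if every sequence converging to it
is eventually isometric to it.

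The most studied noncompact models are the products of a shrinker
$(N^m,g_N,f_N,p_N)$ with a Gaussian factor:
\[
 (\bar M^n,\bar g,\bar f,\bar p)
 =\bigl(N\times\R^d,\ g_N+g_E,\ f_N+\tfrac14|x|^2,\ (p_N,0)\bigr),
 \qquad m,d\ge1.
\]
Round cylinders are rigid, by Li--Wang~\cite{LWcyl} for $d=1$ and
Colding--Minicozzi~\cite{CM} for all $d$. Li--Zhang~\cite{LZ} treated
$H$-stable compact Einstein factors with an obstruction of order three. The
strongest result so far is due to Fang--Li~\cite[Theorem~1.1]{FL}: if $N$ is
compact, Einstein and rigid, then $\bar M$ is rigid. These theorems say nothing
when $N$ can be deformed, as happens for K\"ahler--Einstein manifolds with
complex moduli. Nor do they cover any non-Einstein compact factor.

In this paper we show that the Euclidean factor persists whether or not $N$
deforms.

\begin{theorem}[Pointed splitting]\label{thm:einstein}
Let $(N,g_N)$ be any closed connected Einstein manifold with
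$\Ric=\frac12g_N$, and let $\mathcal U$ be a $C^\infty$ neighborhood of $g_N$.
There is $\epsilon>0$ such that every Ricci shrinker $(M^n,g,f,p)$ with
\[
 d_{\mathrm{pGH}}\bigl((M,g,p),(\bar M,\bar g,\bar p)\bigr)<\epsilon
\]
is isometric to $(N,g')\times\R^d$ for a shrinker metric $g'\in\mathcal U$.
\end{theorem}

So the shrinkers near $N\times\R^d$ are exactly the cylinders over the
shrinkers near $N$. The theorem of Fang--Li is the case in which $N$ is rigid.

The Einstein condition and compactness can both be relaxed. On a shrinker, let
$\nu$ be the probability measure proportional to $e^{-f}\mathrm dV$, let
$\dv_f$ be the weighted divergence, and put $\mathcal L=\Delta_f+2\Rm$. Let
$\mathscr E_\kappa(N)$ be the space of smooth symmetric two-tensors
$\eta\in L^2(\nu_N)$ with $\dv_f\eta=0$ and $\mathcal L\eta=\kappa\eta$. For
integers $j\ge1$ set
\begin{equation}\label{eq:Q}
 Q_j(\eta)=\int_N\Bigl(f_N-\frac m2+j\Bigr)|\eta|^2\dn_N,
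 \qquad \eta\in\mathscr E_{j/2}(N).
\end{equation}
We call $N$ \emph{positive} if $Q_j(\eta)>0$ for all $j\ge1$ and all nonzero
$\eta\in\mathscr E_{j/2}(N)$, and \emph{negative} if all these numbers are
negative. A compact Einstein shrinker has $f_N\equiv m/2$ and is therefore
positive.

\begin{theorem}\label{thm:general}
Let $N$ be a shrinker of bounded curvature that does not split off a line.
Suppose that $N$ is positive, or that it is compact and negative. If
$n$-dimensional shrinkers $M_i$ converge to $N\times\R^d$ in the pointed
Gromov--Hausdorff sense, then for large $i$ they are isometric to
$N_i\times\R^d$, where the $N_i$ are shrinkers converging smoothly to $N$. In
particular, $N\times\R^d$ is rigid if and only if $N$ is rigid.
\end{theorem}

No curvature bound is imposed on the $M_i$. Theorem~\ref{thm:quotient} gives
the corresponding statement for finite quotients when $N$ is compact.
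Positivity can often be checked without knowing the spectrum of $\mathcal L$.

\begin{corollary}\label{cor:examples}
The conclusions of Theorem~\ref{thm:general} hold for every $d$ if $N$ is
\begin{enumerate}
\item[\textup{(i)}] a compact shrinker with $\min f_N\ge m/2-1$;
\item[\textup{(ii)}] a compact K\"ahler--Ricci shrinker of complex dimension
two;
\item[\textup{(iii)}] the four-dimensional FIK shrinker.
\end{enumerate}
Moreover, $\mathrm{FIK}\times\R^d$ is rigid.
\end{corollary}

We do not settle the case of an arbitrary compact shrinker $N$. Factors that
are neither positive nor negative remain open; see Remark~\ref{rem:sign}.

Our main tool is an exact identity on the unknown shrinker. By
Cheng--Zhou~\cite{ChZ}, the nonzero eigenvalues of $-\Delta_f$ are at least
$1/2$, and an eigenfunction with eigenvalue $1/2$ splits off a line. A shrinker
near $\bar M$ has $d$ eigenvalues near $1/2$. Their eigenfunctions serve as
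almost splitting maps in~\cite{CM,LZ,FL}, and we show that they split exactly.
The function $\varphi=f-n/2$ is an eigenfunction with eigenvalue $1$. If
$\Delta_fu=-\lambda u$, integrating the Bochner formula against $1$ and against
$\varphi$ gives
\begin{equation}\label{eq:intro}
 \begin{aligned}
 \int|\nabla^2u|^2\dn&=\lambda\bigl(\lambda-\tfrac12\bigr)\int u^2\dn,\\
 \int\varphi|\nabla^2u|^2\dn
 &=(\lambda-1)\bigl(\lambda-\tfrac12\bigr)\int\varphi u^2\dn.
 \end{aligned}
\end{equation}
When $\lambda$ is slightly larger than $1/2$, the small factor cancels from the
quotient, and the average of $\varphi$ with respect to $|\nabla^2u|^2\nu$ is
close to $-1$. But near an Einstein cylinder with $d=1$ one has
$\min\varphi\approx-1/2$. This contradiction already proves
Theorem~\ref{thm:einstein} for $d=1$, and it has the following effective form.

\begin{theorem}[Spectral gap]\label{thm:gap}
Let $(M^n,g,f)$ be a shrinker with $s:=n/2-\min f<1$. Then $-\Delta_f$ has no
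eigenvalue $\lambda$ with
\[
 \frac12<\lambda<\frac12+\frac{(1-s)^2}{2(1+\sqrt n)^2}.
\]
\end{theorem}

The round sphere has $s=0$ and $\lambda_1=\frac12+\frac1{2(n-1)}$, so for $s=0$
the constant is asymptotically sharp as $n\to\infty$. Earlier gap theorems of
Li--Zhang--Zhang~\cite{LZZ} require at least $n-2$ eigenvalues near $1/2$ and
are deduced from the rigidity of cylinders.

For general $d$ we normalize $\nabla^2u$ in $L^2$ and pass to a limit $A$ on
$\bar M$. Separation of variables writes $\int(\varphi+1)|A|^2\dn$ as a sum of
the forms~\eqref{eq:Q}. For Einstein $N$ and $A=\partial_{x_k}h$, where $h$ is
an infinitesimal deformation of $\bar M$, the sum of these integrals over $k$
is a multiple of the radial obstruction $\sum j^2\|h_j\|^2$
of~\cite[Theorem~4.1]{FL}. That obstruction motivated the present argument.
Since~\eqref{eq:intro} is exact, we need neither a gauge nor a Taylor
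expansion, and the deformations of $N$ create no error terms.

Section~\ref{sec:weighted} collects the weighted estimates and separates
variables on $\bar M$. Section~\ref{sec:identity} proves~\eqref{eq:intro} and
Theorem~\ref{thm:gap}, and studies limits of normalized Hessians.
Section~\ref{sec:global} proves the splitting theorems, and
Section~\ref{sec:examples} verifies the examples.

\section{Weighted analysis near generalized cylinders}\label{sec:weighted}

\subsection{Weighted operators and integral estimates}

On a shrinker $(M^n,g,f,p)$ we write
\[
 \Delta_f=\Delta-\nabla_{\nabla f},\quad
 \dv_fh=\dv h-h(\nabla f,\cdot),\quad
 (\mathcal Lh)_{ab}=\Delta_fh_{ab}+2R_{acbe}h_{ce},\quad
 \varphi=f-\frac n2.
\]
Integrals and $L^2$ norms refer to $\nu$ unless stated otherwise. The traced
soliton equation and the inequality $\mathrm R\ge0$ of~\cite{Chen} give
\begin{equation}\label{eq:phi}
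 \Delta_f\varphi=-\varphi,\qquad |\nabla f|^2\le f.
\end{equation}
By~\cite{CZ,HM},
\begin{equation}\label{eq:growth}
 \tfrac14\bigl(d(p,\cdot)-5n\bigr)_+^2\le f
 \le\tfrac14\bigl(d(p,\cdot)+\sqrt{2n}\bigr)^2,
 \qquad \operatorname{Vol}B(p,t)\le C(n)t^n.
\end{equation}
The spectrum of $-\Delta_f$ is discrete, its nonzero eigenvalues are at least
$1/2$, and eigenfunctions with eigenvalue $1/2$ have zero Hessian~\cite{ChZ}.
If $\Delta_fu=-\lambda u$ on an open set, the commutation formulas
of~\cite{CM} give
\begin{equation}\label{eq:commute}
 \Delta_f\nabla u=\dv_f\nabla^2u=\bigl(\tfrac12-\lambda\bigr)\nabla u,
 \qquad \mathcal L\nabla^2u=(1-\lambda)\nabla^2u.
\end{equation}
Fix a smooth nonincreasing $\zeta$ equal to $1$ on $(-\infty,1]$ and to $0$ on
$[2,\infty)$. For $t\ge1$ the cutoffs $\zeta_t=\zeta(f/t)$ have compact
support, and by~\eqref{eq:phi} they satisfy $|\nabla\zeta_t|\le Ct^{-1/2}$ and
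$|\Delta_f\zeta_t|\le C$.

The following estimate is of a standard type; compare~\cite{CM}.

\begin{lemma}\label{lem:moment}
Let $\chi$ be smooth with compact support. Let $T$ be a smooth tensor with
$\langle\Delta_fT,T\rangle\ge-\Lambda|T|^2$ on the support of $\chi$, where
$\Lambda\ge0$. Then, with $C=C(n,\Lambda)$,
\begin{align}
 \int|\nabla(\chi T)|^2+\int\chi^2f|T|^2
 &\le C\int(\chi^2+|\nabla\chi|^2)|T|^2,\label{eq:moment1}\\
 \int\chi^2f^2|T|^2
 &\le C\int(\chi^2+|\nabla\chi|^2)(1+f)|T|^2.\label{eq:moment2}
\end{align}
In particular, if $T\in L^2$ satisfies the hypothesis on all of $M$, then
$\nabla T$ and $\sqrt f\,T$ are in $L^2$.
\end{lemma}
\begin{proof}
For a compactly supported Lipschitz tensor $S$, \eqref{eq:phi} gives
\[
 \int\varphi|S|^2=\int\langle\nabla f,\nabla|S|^2\rangle
 \le\frac12\int f|S|^2+2\int|\nabla S|^2.
\]
Hence
\begin{equation}\label{eq:hardy}
 \int f|S|^2\le n\int|S|^2+4\int|\nabla S|^2.
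\end{equation}
For compactly supported $w$, integration by parts gives
\begin{equation}\label{eq:cacc}
 \int|\nabla(wT)|^2=\int|\nabla w|^2|T|^2-\int w^2\langle\Delta_fT,T\rangle.
\end{equation}
Combine these with $S=wT$, first for $w=\chi$ and then for
$w=\chi\sqrt{1+f}$, using $|\nabla\sqrt{1+f}|\le1/2$. For the last assertion
take $\chi=\zeta_t$ and let $t\to\infty$.
\end{proof}

\subsection{Convergence of shrinkers and eigenfunctions}

We use the following result of Li--Li--Wang
\cite[Proposition~5.8 and Theorem~1.1]{LLW}; see also
\cite[Section~2]{LWcyl}. If $n$-dimensional shrinkers converge in the pointed
Gromov--Hausdorff sense to a smooth $n$-dimensional shrinker, then their
entropies $\log\int(4\pi)^{-n/2}e^{-f_i}\mathrm dV$ are bounded below, and a
subsequence converges in the smooth pointed Cheeger--Gromov sense, together
with the potentials. The limit of the potentials is the given potential of the
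limit. Indeed, the two have the same Hessian, and at the base point both have
zero gradient and value $\mathrm R$.

From now on $N$ has bounded curvature and does not split off a line, and
$\bar M=N\times\R^d$. To treat quotients we also allow covers of sublevel sets.

\begin{definition}\label{def:approx}
Let each $\Omega_i$ be either a shrinker or a cover, of fixed finite degree, of
a regular sublevel set of the potential of a shrinker. We say that the
$\Omega_i$ \emph{approximate} $\bar M$ if there are embeddings $\Psi_i$ of an
open exhaustion of $\bar M$ into $\Omega_i$ such that
$\Psi_i^*(g_i,f_i)\to(\bar g,\bar f)$ locally smoothly, and for each $t$ there
is a compact $C_t\subset\bar M$ with $\{f_i\le t\}\subset\Psi_i(C_t)$ for large
$i$.
\end{definition}

For complete shrinkers converging to $\bar M$, the last condition follows
from~\eqref{eq:growth}. Let $\nu_i$ be the probability measure on $\Omega_i$
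proportional to $e^{-f_i}\mathrm dV$. By~\eqref{eq:growth}, for each $k$ the
integrals $\int_{\{f_i>t\}}f_i^k\dn_i$ tend to zero uniformly as $t\to\infty$,
and the densities of the $\nu_i$ converge locally smoothly.

\begin{lemma}\label{lem:eigen}
Suppose the $\Omega_i$ approximate $\bar M$. Let $u_{i,0},\dots,u_{i,d}$ be
orthonormal eigenfunctions for the lowest eigenvalues
$\lambda_{i,0}\le\dots\le\lambda_{i,d}$ of $-\Delta_{f_i}$, with Dirichlet
conditions if there is a boundary. Along a subsequence, in suitable orthonormal
coordinates on $\R^d$,
\[
 \lambda_{i,k}\to\tfrac12,\qquad
 \sqrt2\,u_{i,k}\to x_k\ \text{ locally smoothly}\qquad(1\le k\le d).
\]
\end{lemma}
\begin{proof}
Cutoffs of $1,x_1,\dots,x_d$ are admissible test functions, so min--max gives
$\lambda_{i,0}\to0$ and $\limsup\lambda_{i,d}\le1/2$. By~\eqref{eq:hardy},
$\int f_iu_{i,k}^2\le n+4\lambda_{i,k}$, so no $L^2$ mass escapes to infinity.
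By interior elliptic estimates, a subsequence converges to $d+1$ orthonormal
eigenfunctions on $\bar M$ with eigenvalues at most $1/2$. The zeroth is
constant. The others have mean zero, hence eigenvalue $1/2$ and zero Hessian.
Since $N$ does not split off a line, they are linear functions of $x$. Finally,
$\int x_kx_l=2\delta_{kl}$.
\end{proof}

\subsection{Eigentensors on the product}

Let $H_\alpha$, $\alpha\in\mathbb N^d$, be the orthonormal product Hermite
basis on the Gaussian factor, so that
$\Delta_fH_\alpha=-\frac{|\alpha|}2H_\alpha$. The next computation follows the
separation of variables in~\cite[Proposition~2.4 and Theorem~4.1]{FL}.

\begin{proposition}\label{prop:product}
Let $A\in L^2$ be a smooth symmetric two-tensor on $\bar M$ with
$\mathcal LA=\frac12A$ and $\dv_fA=0$. Then $A$ is a finite sum
$\sum_\alpha H_\alpha\eta_\alpha$ with
$\eta_\alpha\in\mathscr E_{(|\alpha|+1)/2}(N)$, and
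\begin{equation}\label{eq:product}
 \int_{\bar M}(\varphi+1)|A|^2\dn=\sum_\alpha Q_{|\alpha|+1}(\eta_\alpha).
\end{equation}
\end{proposition}
\begin{proof}
Let $B$ be the part of $A$ with at least one Euclidean index. The curvature
term vanishes on this parallel subbundle, so $\Delta_fB=\frac12B$. Taking
$w=\zeta_t$ in~\eqref{eq:cacc} and letting $t\to\infty$ gives $B=0$.

Expand $A=\sum H_\alpha\eta_\alpha$ in $L^2$, with $\eta_\alpha$ a tensor on
$N$. Test the two equations against $H_\alpha$ times a compactly supported
tensor on $N$. This is allowed because $A\in L^2$ and the errors from cutting
off $H_\alpha$ tend to zero in $L^2$. We obtain $\dv_f\eta_\alpha=0$ and
$\mathcal L\eta_\alpha=\frac{|\alpha|+1}2\eta_\alpha$ weakly, hence smoothly.

As $N$ has bounded curvature, Lemma~\ref{lem:moment} shows that
$\nabla\eta_\alpha$ and $\sqrt{f_N}\,\eta_\alpha$ are in $L^2$. We may thus
integrate by parts on $N$. It follows that $\eta_\alpha=0$ when $|\alpha|$ is
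large in terms of $\sup|\Rm_N|$, and that $\eta_\alpha\perp\eta_\beta$ when
$|\alpha|\ne|\beta|$.

Write $\varphi=\varphi_N+\varphi_E$ with $\varphi_N=f_N-m/2$ and
$\varphi_E=\frac14\sum_k(x_k^2-2)$. Multiplication by $x_k^2$ changes
$\alpha_k$ by $0$ or $\pm2$ and fixes the other indices, and
$\int x_k^2H_\alpha^2=4\alpha_k+2$. Therefore
$\int\varphi_EH_\alpha H_\beta=|\alpha|\delta_{\alpha\beta}$ whenever
$|\alpha|=|\beta|$. The terms with $|\alpha|\ne|\beta|$ vanish on integrating
over $N$. Hence
\[
 \int\varphi_E|A|^2=\sum_\alpha|\alpha|\int_N|\eta_\alpha|^2,\qquad
 \int(\varphi_N+1)|A|^2=\sum_\alpha\int_N(\varphi_N+1)|\eta_\alpha|^2.
\]
Their sum is~\eqref{eq:product}.
\end{proof}

\section{A Hessian identity for eigenfunctions}\label{sec:identity}

\subsection{The identity and the spectral gap}

\begin{proposition}\label{prop:identity}
Let $(M^n,g,f)$ be any shrinker, and let $\Delta_fu=-\lambda u$ with
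$\int u^2=1$. Put $\eps=\lambda-1/2$. Then the integrals below converge
absolutely, and
\begin{equation}\label{eq:identity}
 \int|\nabla^2u|^2=\lambda\eps,\qquad
 \int\varphi|\nabla^2u|^2=(\lambda-1)\eps\int\varphi u^2,\qquad
 \Bigl|\int\varphi u^2-2\lambda\Bigr|\le2\sqrt{n\lambda\eps}.
\end{equation}
\end{proposition}
\begin{proof}
We have $\frac12\Delta_fu^2=|\nabla u|^2-\lambda u^2$, and the Bochner formula
reads $\frac12\Delta_f|\nabla u|^2=|\nabla^2u|^2-\eps|\nabla u|^2$. So for
smooth compactly supported $w$,
\begin{equation}\label{eq:tested}
 \int w|\nabla u|^2=\int\bigl(\lambda w+\tfrac12\Delta_fw\bigr)u^2,\qquad
 \int w|\nabla^2u|^2=\int\bigl(\eps w+\tfrac12\Delta_fw\bigr)|\nabla u|^2.
\end{equation}
By~\eqref{eq:commute}, Lemma~\ref{lem:moment} applies to $u$ and then to
$\nabla u$. Thus $(1+f)(u^2+|\nabla u|^2)$ and $|\nabla^2u|^2$ are integrable.
For $w=\zeta_t$ and $w=\zeta_tf$ we have $|w|+|\Delta_fw|\le C(1+f)$. Monotone
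convergence on the left and dominated convergence on the right
extend~\eqref{eq:tested} to $w=1$ and $w=f$, and hence to $w=\varphi$.

The choice $w=1$ gives the first identity. The choice $w=\varphi$ gives
\[
 \int\varphi|\nabla u|^2=\eps\int\varphi u^2,\qquad
 \int\varphi|\nabla^2u|^2=(\lambda-1)\int\varphi|\nabla u|^2,
\]
which proves the second. Finally,
$\langle\nabla f,\nabla u\rangle=\lambda u+\Delta u$, so
\[
 \int\varphi u^2=\int\langle\nabla f,\nabla u^2\rangle
 =2\lambda+2\int u\Delta u.
\]
Now use $|\Delta u|\le\sqrt n\,|\nabla^2u|$ and the first identity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Note that $s\ge0$, since $\int\varphi=0$. Let $\lambda=1/2+\eps$ be an
eigenvalue. We may assume $0<\eps<1/2$. Since $\varphi\ge-s$,
\eqref{eq:identity} gives
\[
 s\ge\frac{1-\lambda}{\lambda}\int\varphi u^2
 \ge(1-2\eps)\bigl(1-\sqrt{n\eps/\lambda}\bigr)
 \ge1-2\eps-\sqrt{2n\eps}\ge1-(1+\sqrt n)\sqrt{2\eps}.
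\]
Solving for $\eps$ proves the theorem.
\end{proof}

\subsection{Limits of normalized Hessians}

\begin{lemma}\label{lem:limit}
Suppose the $\Omega_i$ approximate $\bar M$. Let $0\le\chi_i\le1$ be functions
equal to $1$ on $\{f_i\le t_i\}$, where $t_i\to\infty$. Let $A_i$ be smooth
symmetric two-tensors with $\mathcal LA_i=\kappa_iA_i$, where $\kappa_i\to1/2$.
Assume that $\dv_fA_i\to0$ locally uniformly and that
\begin{equation}\label{eq:limit}
 \int\chi_i^2|A_i|^2\dn_i=1,\qquad
 \int\chi_i^2\varphi_i|A_i|^2\dn_i\to-1.
\end{equation}
Then $N$ is not positive. If in addition $\int\chi_i^2f_i^2|A_i|^2\dn_i$ is
bounded, then $N$ is not negative either.
\end{lemma}
\begin{proof}
By interior elliptic estimates, a subsequence converges locally smoothly to a
tensor $A$ on $\bar M$ with $\mathcal LA=\frac12A$ and $\dv_fA=0$.
By~\eqref{eq:limit}, $\int\chi_i^2f_i|A_i|^2\to n/2-1$. Since $f_i\ge0$, the
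mass of $\chi_i^2|A_i|^2$ on $\{f_i>t\}$ is at most $C/t$. Hence
$\int|A|^2=1$. Fatou's lemma gives $\int\bar f|A|^2\le n/2-1$, that is,
\[
 \int_{\bar M}(\varphi+1)|A|^2\le0.
\]
Under the additional hypothesis, the mass of $\chi_i^2f_i|A_i|^2$ on
$\{f_i>t\}$ is also at most $C/t$, so equality holds. Since $A\ne0$, both
conclusions follow from Proposition~\ref{prop:product}.
\end{proof}

The first conclusion needs no control of the geometry far from the base point,
because the weight $\varphi_i+1$ is positive there.

\section{Global splitting}\label{sec:global}

It suffices to prove the splitting statements along a subsequence of any given
sequence, so we pass to subsequences freely.

\subsection{Products}

\begin{proposition}\label{prop:split}
Let shrinkers $M_i$ converge to $\bar M$. Suppose that $N$ is positive, or that
$N$ is negative and $\sup_i\sup_{M_i}|\Rm|<\infty$. Then, along a subsequence,
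$M_i=N_i\times\R^d$ as shrinkers. The projections $y_i:M_i\to\R^d$ converge
locally smoothly to $x$, and $N_i\to N$ smoothly.
\end{proposition}
\begin{proof}
Take the eigenfunctions of Lemma~\ref{lem:eigen} and fix $1\le k\le d$. Suppose
that $\eps_i=\lambda_{i,k}-1/2>0$ along a subsequence, and put
\[
 A_i=(\lambda_{i,k}\eps_i)^{-1/2}\nabla^2u_{i,k}.
\]
By~\eqref{eq:commute}, $\mathcal LA_i=(1-\lambda_{i,k})A_i$ and
$\dv_fA_i=-(\eps_i/\lambda_{i,k})^{1/2}\nabla u_{i,k}\to0$. By
Proposition~\ref{prop:identity},
\[
 \int|A_i|^2=1,\qquad
 \int\varphi_i|A_i|^2
 =\frac{\lambda_{i,k}-1}{\lambda_{i,k}}\int\varphi_iu_{i,k}^2\to-1.
\]
If the curvatures are uniformly bounded, then~\eqref{eq:moment2} with
$\chi=\zeta_t$ and $t\to\infty$ also bounds $\int f_i^2|A_i|^2$. In either case
we contradict Lemma~\ref{lem:limit} with $\chi_i=1$.

Thus $\lambda_{i,1}=\dots=\lambda_{i,d}=1/2$ for large $i$. The components of
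$y_i=\sqrt2(u_{i,1},\dots,u_{i,d})$ have parallel orthonormal gradients. Their
flows identify $M_i$ isometrically with $N_i\times\R^d$, where
$N_i=y_i^{-1}(0)$. The eigenvalue equation becomes
$\langle\nabla f_i,\nabla y_{i,k}\rangle=y_{i,k}/2$, so
$f_i=f_i|_{N_i}+|y_i|^2/4$. Hence $N_i$ is a shrinker containing $p_i$.

Since $y_i\to x$, the implicit function theorem writes $\Psi_i^{-1}(N_i)$, on
each bounded region, as a graph over $N\times\{0\}$ which tends to zero
smoothly. So $N_i\to N$. If $N$ is compact, the graph is all of $N_i$, because
$N_i$ is connected.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:einstein} and~\ref{thm:general}]
For positive $N$, the splitting is Proposition~\ref{prop:split}. This includes
Theorem~\ref{thm:einstein}. For compact negative $N$, it is
Theorem~\ref{thm:quotient} below with the trivial group.

If $N$ is rigid, then $N_i$ is isometric to $N$ for large $i$, so $\bar M$ is
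rigid. Conversely, suppose $\bar M$ is rigid and $N_i\to N$. Then
$N_i\times\R^d$ is isometric to $\bar M$ for large $i$. The functions on
$\bar M$ with zero Hessian are the affine functions of $x$. The isometry
therefore carries each slice $N_i\times\{y\}$ onto a slice $N\times\{x\}$.
\end{proof}

\subsection{Finite quotients}

Let $N$ be compact, and let a finite group $\Gamma$ act freely on $\bar M$ by
isometries preserving $\bar f$. The action has the form
$\gamma(q,x)=(I_\gamma q,\rho(\gamma)x)$ with $\rho:\Gamma\to O(d)$. The next
theorem contains~\cite[Theorem~5.4]{FL}.

\begin{theorem}\label{thm:quotient}
Suppose the compact shrinker $N$ is positive or negative. If $n$-dimensional
shrinkers $M_i$ converge to $\bar M/\Gamma$, then for large $i$ they are
isometric to $((N,g_i')\times\R^d)/\Gamma$, where the $g_i'$ are
$\Gamma$-invariant shrinker metrics converging smoothly to $g_N$. If $N$ is
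rigid, so is $\bar M/\Gamma$.
\end{theorem}

At first the $\Gamma$-cover exists only over a bounded part of $M_i$. We will
bound the curvature globally, which both extends the cover and supplies the
hypothesis of Proposition~\ref{prop:split} for negative $N$. The idea of
combining almost splitting with pseudolocality comes from the extension
arguments of~\cite{CM,LZ}.

Let $\psi^t$ be the flow of $\nabla f/(1-t)$ with $\psi^0=\mathrm{id}$, so that
$g(t)=(1-t)(\psi^t)^*g$ is a Ricci flow. We use two theorems of Li--Wang
\cite[Theorems~22 and~24]{LWheat}, neither of which assumes bounded curvature.
\begin{itemize}
\item If $\mathrm R\le s^{-2}$ on $B(q,s)$, then
$\operatorname{Vol}B(q,s)\ge v s^n$, where $v>0$ depends only on $n$ and a
lower bound for the entropy.
\item There are $\delta_0(n),\epsilon_0(n)>0$ such that, if the local entropy
satisfies $\boldsymbol\nu(B(q,s),g,s^2)>-\delta_0$, then
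$|\Rm_{g(t)}|(q)\le1/t$ for $0<t<\min\{1,\epsilon_0^2s^2\}$.
\end{itemize}
Put $K_0=1+\max|\Rm_N|$. If $|\Rm|\le K_0$ on $B(q,1)\subset M_i$, the first
theorem bounds the injectivity radius at $q$ from below. A ball of definite
radius about $q$ is then close enough to Euclidean for the second theorem to
apply. So there is $\tau\in(0,1/2)$, independent of $i$ and $q$, such that
\begin{equation}\label{eq:pseudo}
 |\Rm|\le K_0\ \text{on }B(q,1)
 \quad\Longrightarrow\quad|\Rm|(\psi^\tau(q))\le1/\tau.
\end{equation}
Set $K=K_0+2/\tau$ and $r=2\sqrt f$, so that $|\nabla r|\le1$. Fix
$r_0>\sqrt{8n}$ so large that $|x|\ge3$ on $\{r=r_0\}\subset\bar M$, and that
\begin{equation}\label{eq:regular}
 |\nabla r|^2=1-\mathrm R/f\ge\tfrac12
 \qquad\text{wherever }r\ge r_0\text{ and }|\Rm|\le K.
\end{equation}

Suppose $|\Rm|\le K$ on $\{r\le L_i\}\subset M_i$, where $L_i\to\infty$ and
$L_i=\infty$ is allowed. By~\eqref{eq:regular}, each set $\{r\le t\}$ with
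$r_0\le t\le L_i$ deformation retracts onto $\{r\le r_0\}$. Over the latter
set, the comparison embedding induces a $\Gamma$-cover from
$\bar M\to\bar M/\Gamma$. This cover extends uniquely to a connected
$\Gamma$-cover $\Omega_i$ of $\{r\le L_i\}$. By uniqueness, the comparison
embeddings lift equivariantly over each fixed sublevel set. Thus the $\Omega_i$
approximate $\bar M$.

\begin{lemma}\label{lem:improve}
If the $L_i$ above are finite, then along a subsequence $|\Rm|\le K_0$ on
$\{r\le L_i-5\}$.
\end{lemma}
\begin{proof}
We work on $\Omega_i$ and drop the index $i$. Constants $C$ may depend on $K$
but not on $i$. Let $u_1,\dots,u_d$ be the Dirichlet eigenfunctions of
Lemma~\ref{lem:eigen}. Let $u$ be one of them, with eigenvalue
$\lambda=1/2+\eps\le3/4$.

\emph{Step 1: polynomial bounds.}
For $t\le0$ the map $\psi^t$ sends $\{r\le L\}$ into itself, so
$|\Rm_{g(t)}|\le K$ there. Shi's local estimates~\cite{Shi} bound every
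derivative of $\Rm$, and hence of $\nabla^2f$, on $\{r\le L-1\}$. By
noncollapsing, the injectivity radius is bounded below there. Also
$|\nabla f|\le L/2$. Thus interior estimates for $\Delta_f$ and $\mathcal L$
hold uniformly after rescaling balls of radius $1/L$ centered in
$\{r\le L-2\}$.

On $\{r\ge r_0\}$ we have $(\Delta_f+\lambda)f=n/2-(1-\lambda)f<0$. The
function $u/f$ is uniformly bounded on $\{r=r_0\}$ and vanishes on $\{r=L\}$.
The maximum principle for $u/f$, followed by interior estimates, gives
\begin{equation}\label{eq:poly}
 |u|\le C(1+f)\ \text{ on }\Omega,\qquad
 |u|+|\nabla u|+|\nabla^2u|\le CL^4\ \text{ on }\{r\le L-2\}.
\end{equation}

\emph{Step 2: the Hessian is exponentially small.}
Set
\[
 \chi=\zeta(r-L+5),\qquad E=\int\chi^2|\nabla^2u|^2,\qquad
 \delta=L^{n+12}e^{-(L-4)^2/4}.
\]
We claim that $E\le C\delta$. The functions $\Delta_f\chi^2$ and
$(\Delta_f+1)(\chi^2\varphi)$ are $O(L^3)$ and are supported in
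$\{L-4\le r\le L-3\}$. This annulus has measure at most
$CL^ne^{-(L-4)^2/4}$. Apply~\eqref{eq:tested} with $w=\chi^2$ and
$w=\chi^2\varphi$, and use~\eqref{eq:poly}. This gives
\[
 E=\lambda\eps\int\chi^2u^2+O(\delta),\qquad
 \int\chi^2\varphi|\nabla^2u|^2
 =(\lambda-1)\eps\int\chi^2\varphi u^2+O(\delta).
\]
By~\eqref{eq:poly} and the uniform tail bounds, the integrals on the right
converge to $\frac12\int_{\bar M}x_k^2=1$ and
$\frac12\int_{\bar M}\varphi x_k^2=1$.

Suppose $E/\delta\to\infty$ along a subsequence. Then $\eps/E\to2$, and
$A=E^{-1/2}\nabla^2u$ satisfies~\eqref{eq:limit}. Moreover,
$\mathcal LA=(1-\lambda)A$ and $\dv_fA=-\eps E^{-1/2}\nabla u\to0$.
By~\eqref{eq:moment2} and~\eqref{eq:poly},
\[
 \int\chi^2f^2|A|^2\le C\int\chi^2(1+f)|A|^2+C\delta/E\le C.
\]
This contradicts Lemma~\ref{lem:limit} and proves the claim.

Let $\Omega'=\{r\le L-5\}$ and $q\in\Omega'$. On $B(q,1/L)$ we have $\chi=1$
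and $|f-f(q)|\le1$. Interior estimates for
$\mathcal L\nabla^2u=(1-\lambda)\nabla^2u$ give, for large $L$,
\begin{equation}\label{eq:small}
 \sum_{j=2}^4|\nabla^ju|^2(q)\le CL^{n+4}e^{(L-5)^2/4}\delta
 \le CL^{2n+16}e^{-L/2}\le e^{-2L/5}.
\end{equation}

\emph{Step 3: transport of the curvature bound.}
Put $y=\sqrt2(u_1,\dots,u_d)$. By~\eqref{eq:regular}, each point of $\Omega'$
is joined to $\{r\le r_0\}$ by a flow line of $\nabla f$ of length at most
$2L$. By~\eqref{eq:small} and Lemma~\ref{lem:eigen}, it follows that
$\langle\nabla y_k,\nabla y_l\rangle\to\delta_{kl}$ uniformly on $\Omega'$.
Since $\langle\nabla f,\nabla y_k\rangle=\lambda_ky_k+\Delta y_k$, we also have
\begin{equation}\label{eq:monotone}
 \langle\nabla f,\nabla|y|\rangle\ge|y|/4
 \qquad\text{on }\Omega'\cap\{|y|\ge1\}.
\end{equation}
On $\{r=r_0\}$ we have $|y|\ge2$. Following $\nabla f$ outward and
using~\eqref{eq:monotone}, we see that
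$\Omega'\cap\{|y|\le1\}\subset\{r\le r_0\}$.

Start at a point of $\Omega'\cap\{|y|\ge1\}$ and follow
$-\nabla|y|=-\sum_k(y_k/|y|)\nabla y_k$. By~\eqref{eq:monotone}, $f$ decreases,
so the curve stays in $\Omega'$. Since $|\nabla|y||^2\ge1/2$ and $|y|\le CL^2$,
it reaches $\{|y|=1\}$ within time $CL^2$. The derivative of $|\Rm|^2$ along
$\nabla y_k$ is the first variation of $|\Rm|^2$ under the metric variation
$2\nabla^2y_k$. By~\eqref{eq:small}, its absolute value is at most
$Ce^{-L/5}$. Therefore
\[
 \max_{\Omega'}|\Rm|^2\le\max_{\{r\le r_0\}}|\Rm|^2+CL^2e^{-L/5},
\]
and the right side converges to $\max|\Rm_N|^2<K_0^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quotient}]
Let $L_i$ be the supremum of those $L$ for which $|\Rm|\le K$ on
$\{r\le L\}\subset M_i$. Smooth convergence gives $L_i\to\infty$. Suppose that
$L_i<\infty$ along a subsequence. At a local minimum of $f$ we have $f\le n/2$
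by~\eqref{eq:phi}, so $\{r\le L_i\}$ is the closure of $\{r<L_i\}$. Hence
$|\Rm|\le K$ on $\{r\le L_i\}$. Since $r$ is proper, there is a point $z_i$
with $r(z_i)=L_i$ and $|\Rm|(z_i)=K$.

The point $q_i=(\psi^\tau)^{-1}(z_i)$ is reached from $z_i$ by following
$-\nabla f$ for time $-\log(1-\tau)\ge\tau$. By~\eqref{eq:regular}, $\log r$
decreases at rate at least $1/4$ while $r\ge r_0$. For large $i$ this gives
\[
 r(q_i)\le\max\{r_0,e^{-\tau/4}L_i\}\le L_i-6.
\]
By Lemma~\ref{lem:improve}, $|\Rm|\le K_0$ on $B(q_i,1)$. Then
\eqref{eq:pseudo} gives $K\le1/\tau$, a contradiction.

So $|\Rm|\le K$ on $M_i$ for large $i$. The covers $\Omega_i$ are now complete
shrinkers, with $M_i=\Omega_i/\Gamma$, and they converge equivariantly to
$\bar M$. Proposition~\ref{prop:split} gives $\Omega_i=N_i\times\R^d$ with
$N_i$ compact. The deck group preserves $f_i$, so it acts by isometries on
$N_i$ and by a representation $\rho_i:\Gamma\to O(d)$ on $\R^d$. Since
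$y_i\to x$, we have $\rho_i\to\rho$.

Recall that all homomorphisms of a finite group into a Lie group which are
close to a given one are conjugate to it~\cite{Weil}. Thus $\rho_i$ is
conjugate to $\rho$ in $O(d)$. The graph $\Psi_i^{-1}(N_i)$ is
$\Gamma$-invariant, and its projection to $N$ is an equivariant diffeomorphism.
Transporting the metric of $N_i$ by this map gives $g_i'$ and proves the first
assertion.

If $N$ is rigid, there are isometries $\theta_i:(N,g_i')\to(N,g_N)$ for large
$i$. A subsequence converges uniformly to an isometry of $g_N$. Composing with
its inverse, we may assume $\theta_i\to\mathrm{id}$. The homomorphisms
$\gamma\mapsto\theta_iI_\gamma\theta_i^{-1}$ into $\operatorname{Isom}(N,g_N)$
then converge to $\gamma\mapsto I_\gamma$, so they are eventually conjugate to
it. Hence $M_i$ is isometric to $\bar M/\Gamma$.
\end{proof}

\section{Non-Einstein factors}\label{sec:examples}

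\begin{proof}[Proof of Corollary~\ref{cor:examples}]
Since $\Delta_f\varphi_N=-\varphi_N$, the set $\{\varphi_N=-j\}$ has empty
interior for every $j\ge1$. Consequently,
\begin{equation}\label{eq:criterion}
 Q_j\ \text{is positive definite whenever}\ \min f_N\ge m/2-j.
\end{equation}
This proves (i).

For (ii), a compact K\"ahler--Ricci shrinker surface is either Einstein or the
toric soliton on the blowup of $\mathbb{CP}^2$ at one or two points
\cite{Tian,TZ,WZ}. In the toric cases the anticanonical moment polygons are
\[
 P_1=\{z_1,z_2\ge-1,\ |z_1+z_2|\le1\},\qquad
 P_2=\{|z_1|,|z_2|\le1,\ z_1+z_2\ge-1\}.
\]
By~\cite{WZ}, $\varphi_N=\langle\xi,z\rangle$, where $\xi$ is the unique vector
with $\int_Pz\,e^{-\langle\xi,z\rangle}\mathrm dz=0$. By symmetry,
$\varphi_N=ct$ with $t=z_1+z_2\ge-1$, and $c$ is the zero of the decreasing
function $F(c)=\int_Pte^{-ct}\mathrm dz$. The density of $t$ is $2+t$ on
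$[-1,1]$ for $P_1$, and $2-|t|$ on $[-1,2]$ for $P_2$. In both cases
$F(0)=2/3$, while
\[
 F(1)=e-9e^{-1}<0\ \text{ for }P_1,\qquad
 F(1)=e-4+4e^{-2}<0\ \text{ for }P_2.
\]
So $0<c<1$ and $\varphi_N>-1$, and (i) applies.

The FIK shrinker~\cite{FIK} has bounded curvature and does not split off a
line. Since $m=4$ and $f_N\ge0$, \eqref{eq:criterion} covers all $j\ge2$.
Naff--Ozuch~\cite[Theorem~1]{NO} proved that on this shrinker $\mathcal L$ is
negative on the tensors in $\ker\dv_f$ orthogonal to $\Ric$. As
$\mathcal L\Ric=\Ric$, this gives $\mathscr E_{1/2}(N)=0$. So FIK is positive,
which proves (iii). Finally, FIK is rigid by
Li--Yan--Zhang~\cite[Corollary~6.14]{LYZ}, and hence so is
$\mathrm{FIK}\times\R^d$.
\end{proof}

\begin{remark}\label{rem:sign}
One always has $\Ric\in\mathscr E_1(N)$. Using
$2|\Ric|^2=\mathrm R-\Delta_f\mathrm R$ and
$\mathrm R=\varphi_N+m/2-|\nabla\varphi_N|^2$, integration by parts gives
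\[
 Q_2(\Ric)=\int_N\mathrm R\,(\varphi_N+1)
 =\frac12\Bigl(m-\int_N\varphi_N^3\Bigr).
\]
Hence, if $N$ is compact and $\Ric$ spans
$\bigoplus_{j\ge1}\mathscr E_{j/2}(N)$, Theorem~\ref{thm:general} applies
unless $\int_N\varphi_N^3=m$.

Not every shrinker is positive. Consider the shrinker of~\cite{FIK} on
$\mathcal O(-3)\to\mathbb{CP}^3$, for which $m=8$. Its moment coordinate
$t\in[1,\infty)$ has probability density $\varpi$ proportional to
$t^3e^{-ct}$ and has mean $4$, and $\varphi_N=c(t-4)$. Put
$\beta=\varpi(1)>0$. Integrating the derivative of $t\varpi(t)(t-4)^k$ for
$k=0,1,2$ gives
\[
 c=1+\frac\beta4,\qquad
 \int_N\varphi_N^3=c(2-\beta)(4-3\beta)+9c^2\beta
 =8+\beta+5\beta^2+\frac{21}{16}\beta^3.
\]
Thus $Q_2(\Ric)<0$ in this example. We do not know whether the conclusion of
Theorem~\ref{thm:general} holds for every compact shrinker $N$.
\end{remark}

\end{document}
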